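\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\bpf}{\noindent {\em Proof. }}
\newcommand{\epf}{\qed \vspace{+10pt}}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\newtheorem{defn}[tm]{Definition}
\newcommand{\proj}{\mathbb P}
\newcommand{\com}{\mathbb C}
\newcommand{\oh}{\mathcal O}
\newcommand{\cn}{\mathcal N}
\newcommand{\cd}{\mathcal D}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\Up}{\Upsilon}
\newcommand{\wbar}{\overline{W}}

\begin{document}
\title{The Severi problem relative to a conic: Components of families of plane curves with fixed multiple points and tangencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find the irreducible components of the variety of integral plane curves of degree $d$ and geometric genus $g$ having prescribed contact with a smooth conic. The contact orders are arbitrary. Any of the contact points may be fixed, in any position, and fixed points may coincide. The only invariant of a component is the splitting type in the double cover branched along the conic. This solves the Severi problem, for every class and every genus, on the blow-up of the plane at any number of points of a conic.
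\end{abstract}
\maketitle
\pagestyle{plain}
\tableofcontents

\section{Introduction}

We determine the irreducible components of the generalized Severi varieties of the complex projective plane relative to a smooth conic, and of $\proj^1\times\proj^1$ relative to the diagonal. It follows that if $X$ is the blow-up of the plane at any number of distinct points of a smooth conic, then the integral curves of given class and geometric genus on $X$ form an irreducible family (when there are any). These surfaces have unbounded Picard number, and they include all del Pezzo surfaces of degrees 4 and 5.

The Severi problem asks whether the integral curves of given class and geometric genus on a surface form an irreducible family. J. Harris solved it for $\proj^2$ ([H]). I. Tyomkin solved it for Hirzebruch surfaces ([Ty]), and K. Christ, X. He and Tyomkin solved it for $\proj^2$ in every characteristic, by tropical methods suited to toric surfaces ([CHT]). D. Testa treated curves of genus 0 on del Pezzo surfaces ([Te]). For arbitrary class and genus, we know of no solution in the literature even for the plane blown up at four general points.

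L. Caporaso and Harris introduced Severi varieties with tangency conditions along a line ([CH]). A. Zahariuc proved that these are irreducible when the fixed contact points are general ([Z]). R. Vakil found the dimensions of the corresponding varieties for a conic, and a recursion for their degrees ([V1], [V2]). For a conic, irreducibility can fail: a curve that is everywhere tangent to the conic may lift to the double cover of the plane, with various bidegrees. E. Artal Bartolo and H. Tokunaga ([AT]), and S. Bannai and T. Shirane ([BS]), used this invariant to construct Zariski tuples. Our theorem says that there is no other invariant.

The closest earlier work is [Z]. As there, we argue by induction on the degree, and connect the degenerations of [CH] to one another by elementary operations. From Vakil we take a dimension bound and the list of possible degenerations (Theorem \ref{vakil}). We use neither Harris's theorem nor the monodromy of the nodes.

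\subsection{Examples}
Table \ref{table1} gives the number of components of the family of integral curves of degree $d$ and genus $g$ that are tangent to a conic at $d$ distinct points (Corollary \ref{count}). The numbers are the same whether the points are fixed or free. For instance, sextics of genus 3 form three families. Those of the first lift with bidegree $(3,3)$, those of the second lift with bidegree $(2,4)$, and those of the third do not lift.

\begin{table}[h]
\begin{center}
\begin{tabular}{|c|ccccccccccc|}
\hline
$g$ & 0&1&2&3&4&5&6&7&8&9&10\\
\hline
$d=4$ & 2&2&1&1&&&&&&&\\
$d=5$ & 2&2&2&1&1&1&1&&&&\\
$d=6$ & 3&3&3&3&2&1&1&1&1&1&1\\
$d=7$ & 3&3&3&3&3&2&2&1&1&1&1\\
$d=8$ & 4&4&4&4&4&4&3&3&3&2&1\\
\hline
\end{tabular}
\end{center}
\caption{Numbers of families of curves everywhere tangent to a conic}
\label{table1}
\end{table}

\section{Statement of results}

Let $(S,E)$ be either $\proj^2$ with a smooth conic, or $Q=\proj^1\times\proj^1$ with the diagonal. Let $\iota$ be the involution exchanging the factors of $Q$, and $\pi:Q\to\proj^2$ the quotient map, which is branched along the conic. For a curve class $\be$, put
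$$
\ka=\ka(\be)=-(K_S+E)\cdot\be .
$$
Thus $\ka=d$ for a plane curve of degree $d$, and $\ka=a+b$ for a curve of bidegree $(a,b)$. On both surfaces $\ka(E)=2$. We call curves with $\ka=1$ {\em lines}.

A {\em datum} consists of a class $\be$, a genus $g$, and a list of marked points $x_i$ with positive integer {\em weights} $w_i$, where $\sum w_i=E\cdot\be$. Each $x_i$ is either {\em free} or {\em assigned} to a point $p_i\in E$. The $p_i$ need not be distinct. The {\em generalized Severi variety} $V$ of the datum parametrizes maps $f:C\to S$ of class $\be$, together with distinct points $x_i\in C$, such that
\begin{enumerate}
\item $C$ is smooth and connected of genus $g$, and $f$ is birational onto a curve other than $E$;
\item $f^*E=\sum w_ix_i$, and $f(x_i)=p_i$ if $x_i$ is assigned.
\end{enumerate}
Assigned points with the same weight and the same image are not distinguished from each other. So if all points are assigned, $V$ injects into the linear system $|\be|$.

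A map $f$ to $\proj^2$ is {\em split of type $\{a,b\}$} if it lifts to a map to $Q$ of bidegree $(a,b)$. It is split exactly when all $w_i$ are even and the 2-torsion line bundle $f^*\oh(1)(-\sum \frac{w_i}{2}x_i)$ is trivial. Being split, and the type, are therefore constant on each component of $V$. All other maps to $\proj^2$, and by convention all maps to $Q$, are called {\em unsplit}. Our main result is the following.

\begin{tm}
\label{main}
Fix any datum.
\begin{enumerate}
\item[(a)] If $S=Q$, then $V$ is empty or irreducible.
\item[(b)] If $S=\proj^2$, then the unsplit locus of $V$ is empty or irreducible, and so is the locus of each type $\{a,b\}$. In particular, $V$ is empty or irreducible if some weight is odd.
\end{enumerate}
\end{tm}

\subsection{Relationship to Severi varieties of rational surfaces}

\begin{co}
\label{severi}
Let $X$ be obtained from $S$ by any sequence of blow-ups, each at a point of the proper transform of $E$. Consider the variety of integral curves on $X$ of a given class and geometric genus. If $S=Q$, or if $S=\proj^2$ and the points are distinct points of $E$, this variety is empty or irreducible. If $S=\proj^2$ and some points are infinitely near, it has at most one unsplit component and at most one component of each type.
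\end{co}

\subsection{Counting components}

\begin{co}
\label{count}
Let $S=\proj^2$, $d\ge2$ and $0\le g\le\binom{d-1}{2}$. Suppose that all weights are even and that the $p_i$ are distinct. Then $V$ has exactly one split component for each integer $a$ with
$$
1\le a\le d/2,\qquad g\le(a-1)(d-a-1).
$$
It has exactly one further component if $g\geq1$, and none if $g=0$.
\end{co}

\subsection{The strategy}

If a curve with assigned contact points is made to pass through one more point of $E$, it breaks into $E$ and a residual curve. So every component of $V$ has some boundary divisor of this kind. We show that every unsplit component has the {\em same} one, and that only one branch of $V$ passes through it.

To pass from one divisor to another, we let two special points of $E$ collide. This creates a node in the source of the stable map. The node persists along a second divisor, which we identify by counting dimensions. These operations do not suffice when the residual curve is split and the original curve is not. In that case we pass through a divisor whose maps contract an elliptic curve, and travel between two cusps of a modular curve (Lemma \ref{elliptic}).

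\subsection{The case of a line}

Blow up a point of the diagonal and contract the two rulings through it. The result is $\proj^2$, and the diagonal becomes a line. Plane curves of degree $d$ correspond to curves of bidegree $(d,d)$ with $d$ additional points of weight 1 assigned to the center of the blow-up. So Theorem \ref{main}(a) contains the irreducibility theorems of [H] and [Z], and removes the generality assumption in the latter.

\section{Proof of results}

\subsection{Dimension counts}
\label{dims}

Let $F$ be the number of free points, and put
$$
\Up=\ka+g-1+F .
$$
The space of stable maps to $S$ has dimension at least $-K_S\cdot\be+g-1$ at every point. Adding the marked points and imposing the contact conditions, we see that each component of $V$ has dimension at least $\Up$.

For a component $W$ of $V$, let $\wbar$ be the normalization of its closure in the space of marked stable maps. A point of $\wbar$ determines a stable map, and we use the same symbol for both. Local arguments take place on orbifold charts.

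\begin{defn}
A stable map is of {\em type II} if its source is $Z\cup R$, where $Z$ maps isomorphically to $E$, and the {\em residual curve} $R$ has the following properties. It is smooth, and may be disconnected or empty. Each of its components maps birationally onto a curve other than $E$. The pullback of $E$ to $R$ is
$$
\sum_{x_i\in R}w_ix_i+\sum_{j=1}^k\ga_jy_j ,
$$
where $y_1,\dots,y_k$ are the nodes $Z\cap R$. We call $\ga_j$ the {\em weight} of $y_j$. The marked points on $Z$ are said to be {\em absorbed}.
\end{defn}

The next statement is the case without free points of [V2], Theorems 3.1 and 3.3, which rest on [V1], Theorems 2.1 and 3.1. The $p_i$ are allowed to coincide there.

\begin{tm}[Vakil]
\label{vakil}
Let $S=\proj^2$, and let all points be assigned.
\begin{enumerate}
\item[(a)] Each component of $V$ has dimension at most $\Up$. If equality holds, its general member is an immersion.
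\item[(b)] Let $q\in E$ be general. In the closure of $V$ in the space of unmarked stable maps, consider a component of the locus of maps whose image contains $q$. If its images move in a family of dimension $\Up-1$, then its general member is of type II.
\end{enumerate}
\end{tm}

\begin{pr}
\label{dimension}
For any datum on either surface, each component $W$ of $V$ has dimension $\Up$. Its general member $f$ is an immersion, and sends the free points to general points of $E$. If $S=Q$, then $\pi\circ f$ is birational onto its image.
\end{pr}

\bpf
Suppose that all points are assigned. For $\proj^2$, use Theorem \ref{vakil}(a). On $Q$, an $\iota$-invariant curve is the preimage of a plane curve of degree $\ka/2$ and genus at most $g$ that meets the conic only at the $p_i$. Such curves depend on at most $\ka/2+g-1<\Up$ parameters. So $\pi\circ f$ is birational onto its image for general $f$. Composition with $\pi$ preserves $\ka$ and doubles the weights, so the claims follow from those for the plane.

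If there are free points, the fibers of $W\to E^F$ have dimension at most $\Up-F$. So this map is dominant, and the claims follow from those for its fibers.
\epf

By Proposition \ref{dimension}, maps of type II depend on at most
\begin{equation}
\label{typeII}
\sum_{A\subset R}\bigl(\ka(A)+g(A)-1\bigr)+k+F=\Up-1
\end{equation}
parameters, where $A$ runs over the components of $R$. The terms $k+F$ count the positions on $E$ of the nodes and the free points. If one of these positions is fixed, or two are required to be equal, the bound drops to $\Up-2$.

A {\em type II divisor} is an irreducible divisor of $\wbar$ whose general member is of type II. By (\ref{typeII}), in such a divisor the free absorbed points move freely on $Z$, and the curves $A$ move independently. Each $A$ runs over a component of its own generalized Severi variety, in which the nodes are free points. We call this component {\em the family of $A$}.

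\begin{pr}
\label{exists}
If $\ka\ge2$, every $\wbar$ has a type II divisor.
\end{pr}

\bpf
Let $S=\proj^2$, with all points assigned. The closure of $W$ in $|\be|$ is projective of dimension $\Up\geq1$, and the curves through $q$ form a hyperplane section. So Theorem \ref{vakil}(b) gives a divisor of unmarked maps of type II. Its general member is an immersion on each component, and its nodes lie over general points of $E$. Hence the marked points tend to distinct smooth points, and the marked limit is also of type II.

For $S=Q$, compose with $\pi$, and lift the resulting divisor. If there are free points, apply the result to general fibers of $W\to E^F$, and let the positions vary.
\epf

The last step applies to all our statements about the existence of type II divisors. It is enough to prove them when all points are assigned.

\subsection{Producing divisors}

We will use four standard facts about a point $f_0\in\wbar$. Here $\eta$ denotes a local equation of $E$.

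\begin{enumerate}
\item[{\bf F1.}] Any node of $f_0$ persists along some divisor of $\wbar$ through $f_0$, namely a component of the zero locus of its smoothing parameter.

\item[{\bf F2.}] Let $Y$ be a connected component of $f_0^{-1}(E)$ that maps to a point. ($Y$ may itself be a point.) By the argument principle, the total weight of the marked points on $Y$ equals the total contact order with $E$ of the branches meeting $Y$. In particular, $Y$ contains a marked point.

\item[{\bf F3.}] At a node lying over $E$, the winding number of $\eta$ along the vanishing cycle is the same for all nearby members of $W$. Indeed, $\eta$ has no zeros near the node, and these members form a connected set because $\wbar$ is normal.

\item[{\bf F4.}] If $S=\proj^2$, then $f_0$ determines an admissible double cover of its source, with an equivariant map to $Q$, and these vary continuously. For a member of $W$, the cover is the normalization of $C\times_{\proj^2}Q$, given locally by $\sqrt\eta$. This holds because the space of twisted stable maps to $[Q/\iota]$ is proper and quasi-finite over the space of stable maps to $\proj^2$ ([AV], Theorem 1.4.1).
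\end{enumerate}

Fact F2 has the following consequence.
\begin{enumerate}
\item[($*$)] Let $Y$ be a component of $f_0$ mapping into $E$, and consider the nodes that join $Y$ to components not mapping into $E$. If one of them persists in a nearby map $f_1$, then the component of $f_1$ specializing to $Y$ maps into $E$. If that component maps into $E$, then all of these nodes persist, with the same contact orders.
\end{enumerate}
Indeed, the outer branch at the node still meets $E$. There is no marked point nearby, so it can do so only at the node, and the node is not isolated in $f_1^{-1}(E)$. Also, a curve mapping into $E$ cannot specialize to one that does not.

\begin{lm}
\label{three}
Suppose that $f_0\in\wbar$ has source $Z\cup T\cup R$. Here $Z$ maps isomorphically to $E$, the curve $R$ is smooth, and each component of $R$ maps birationally onto a curve other than $E$. The curve $T$ is a contracted $\proj^1$ with exactly three special points: the node $\nu=T\cap Z$, and two points $a,b$. Each of $a,b$ is a marked point or a node with $R$, and they are not both assigned points. Let $\om$ be the total weight of the marked points on $T$, minus the total contact order of $R$ at $T\cap R$.

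Then there are divisors of $\wbar$ through $f_0$ whose general members are obtained as follows.
\begin{enumerate}
\item[(a)] If $\om<0$: smooth $\nu$ only. This divisor is of type II.
\item[(b)] If $\om<0$: smooth the nodes $T\cap R$ only. The curve $Z$ still maps to $E$, and the new component has contact $-\om$ at $\nu$.
\item[(c)] If $\om>0$: smooth the nodes $Z\cap R$ only. The component specializing to $Z$ does not map into $E$, and has contact $\om$ at $\nu$.
\end{enumerate}
\end{lm}

\bpf
Let $f_1$ be a general member, close to $f_0$, of a divisor through $f_0$. Let $Z_1$ and $T_1$ be the components of its source whose specializations contain $Z$ and $T$. If $\nu$ persists, then $Z_1$ and $T_1$ do not both map into $E$. Otherwise all nodes would persist, and $a$ and $b$ would have the same image, which leaves at most $\Up-2$ parameters.

Suppose that $\nu$ persists. If $T_1$ maps into $E$, then $Z_1$ does not. By ($*$) we are in the situation of (c), and F2 shows that the contact at $\nu$ is $\om$. So $\om>0$. If $T_1$ does not map into $E$, the nodes $T\cap R$ are smoothed, by ($*$). The argument principle shows that $T_1$ has contact $-\om$ at $\nu$, so $\om\le0$. If $\om<0$, then $Z_1$ maps into $E$ by F2. Applying F1 to $\nu$ now gives (b) and (c).

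If $\om<0$, there is a node in $T\cap R$. Apply F1 to it. Then $T_1$ maps into $E$, so $\nu$ cannot persist, by the previous paragraph. This gives (a).
\epf

The new component in (b) or (c) is birational onto its image whenever the curve it specializes to has reduced image.

\subsection{Absorbing the contact points}

Call a type II divisor {\em full} if it absorbs all free points and, over each $p_i$, a marked point of the largest weight.

\begin{lm}
\label{move}
Suppose that $\ka=1$ or that $\wbar$ has a full divisor. Let $y$ be a free point, and $p\in E$. Then $y$ can be specialized in each of the following ways:
\begin{enumerate}
\item[(a)] to lie over $p$, if no point is assigned to $p$;
\item[(b)] to coincide with a marked point of largest weight over $p$, if there is one;
\item[(c)] to coincide with any other free point.
\end{enumerate}
In each case the limit can be taken to be a general member of a component of the generalized Severi variety of the new datum. (In (b) and (c) the two weights are added, and the stable limit has a contracted tail carrying the two points.)
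\end{lm}

\bpf
This is clear for lines. Otherwise, take a general member of the full divisor, and move $y$ along $Z$. For (b) and (c), apply Lemma \ref{three}(c). For (a), take a component of the divisor $f(y)=p$ through the limit. Its general member is not of type II, by the remark after (\ref{typeII}). So $Z$ leaves $E$, and by ($*$) no node persists. In all cases the new generalized Severi variety has dimension $\Up-1$, so the divisor gives a whole component of it.
\epf

\begin{lm}
\label{exchange}
Let all points be assigned. Let $A$ be a residual component of a type II divisor, with a node $y$ of weight $\ga$, and suppose that Lemma \ref{move} applies to the family of $A$. Let $p\in E$. Let $w$ be the largest weight of a marked point of $A$ over $p$, and $w'$ the weight of the absorbed point over $p$. (A missing point has weight 0.)

If $w\ne w'$ and $\ga+w-w'>0$, then $\wbar$ has a type II divisor in which these two points have changed places and $y$ has weight $\ga+w-w'$. The other discrete data are unchanged.
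\end{lm}

\bpf
In this proof we forget the marked points, and work on the normalized closure of $W$ in the space of unmarked maps. Specialize $y$ to $p$ by Lemma \ref{move}(a) or (b). The limit $f_0$ has a node over $p$, at which $A$ is immersed and has contact $\ga+w$.

Choose coordinates $(\xi,\eta)$ centered at $p$ so that $\xi$ is a coordinate on both branches. For maps near $f_0$, the function $\xi$ makes a neighborhood of the node a double cover of a disc. So we may write this neighborhood as
$$
uv=s,\qquad \xi=u+v+\epsilon,
$$
where $Z=\{v=0\}$ and $A=\{u=0\}$. For members of $W$, the marked points in this neighborhood have weights $w$ and $w'$. (This holds near the given divisor, and hence everywhere by connectedness.) They are zeros of $\xi$, and so have coordinates $(u_1,u_2)$ and $(u_2,u_1)$, with $u_1u_2=s$. A missing point is taken to be the other zero of $\xi$. By normality, $u_1$ and $u_2$ extend to holomorphic functions vanishing at $f_0$. Define $\phi$ by
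$$
\eta=\phi\cdot(v-u_2)^w\,(v-u_1)^{w'}\,v^{\ga-w'} .
$$
On a smooth annulus, $\phi$ has no zeros or poles, and its winding number is 0.

Take a general point $f_1$ of a component of $\{u_2=0\}$, and an arc through $f_1$ whose other points are in $W$. On the surface $uv=s$ over this arc, the divisor of $\phi$ is supported on the branch $\{v=0\}$. So $\phi$ is a unit times a power of $v$. Its winding number is 0, so it is a unit. On a circle $|u|=\text{const}$ we have $v=u_1u_2/u$, and so
$$
\eta=(\text{unit})\cdot u_1^{\ga}\,u_2^{\ga+w-w'} .
$$
Hence $f_1$ maps the branch $\{v=0\}$ into $E$, and all nodes persist. Moreover $u_1\neq0$ at $f_1$, since maps with a node over $p$ depend on only $\Up-2$ parameters. The point of weight $w$ is now $(u_1,0)\in Z$, and the point of weight $w'$ is $(0,u_1)\in A$. On $A$, the function $\eta$ vanishes to order $\ga+w-w'$ at the node.
\epf

\begin{pr}
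\label{full}
If $\ka\ge2$, every $\wbar$ has a full divisor.
\end{pr}

\bpf
Use induction on $\ka$, with all points assigned. By Proposition \ref{exists}, we can choose a type II divisor whose total absorbed weight is maximal. If it is not full, then $w>w'$ for some $p$ and some residual component $A$. Lemma \ref{exchange} then increases the absorbed weight, a contradiction.
\epf

So Lemmas \ref{move} and \ref{exchange} always apply. Let $n$ be the total weight absorbed by a full divisor. It depends only on the datum. Since $R$ has class $\be-E$, the weights of the nodes of a full divisor add up to
$$
N=n-E^2 .
$$
If $\ka\ge3$, then $N\ge1$.

\begin{lm}
\label{pencil}
If some marked point $x$ is the only one over its image, and $N\le1$, then $g=0$.
\end{lm}

\bpf
Let $w_p$ be the largest weight over $p$. Choose an effective divisor $D$ of degree $E^2$ on $E$ with $D\ge\sum w_p\,p-f(x)$. The curves of $|E|$ containing $D$ form a pencil. Either $f(C)$ lies in one of them, or the pencil pulls back to a pencil on $C$ with base divisor at least $f^*E-x$, and so with moving part of degree 1. In both cases $C$ is rational.
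\epf

\subsection{Merging and breaking nodes}

The operations of this subsection and the next start from a type II divisor of $\wbar$, with all points assigned. They produce another one with the same absorbed points.

\begin{lm}
\label{merge}
Let $y_1,y_2$ be nodes on different residual components $A_1,A_2$. Then $A_1$ and $A_2$ can be replaced by one component, and $y_1$ and $y_2$ by one node of weight $\ga_1+\ga_2$, except possibly in the following case. Both $A_i$ are lines with a single node, and they are rulings of the same family on $Q$, or lines in $\proj^2$ through the same assigned point, or tangent lines of the conic.
\end{lm}

\bpf
Choose members of the two families with $f(y_1)=f(y_2)$ a general point of $E$. Unless $A_i$ is a line with a single node, it still moves once $f(y_i)$ is fixed. So outside the exceptional case we can make the two images distinct. In the stable limit, a contracted $\proj^1$ joins $Z$ to $y_1$ and $y_2$. Apply Lemma \ref{three}(b).
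\epf

Say that a free point $x$ of a component $W$ {\em breaks} if $\wbar$ has a divisor whose general member is as follows. It consists of a smooth curve $C'$, and a contracted $\proj^1$ that carries $x$ as its only marked point and meets $C'$ twice. Each component of $C'$ is birational onto a curve other than $E$. The two contact orders add up to the weight of $x$. If $C'$ is connected, we say that $x$ {\em breaks connectedly}.

By a dimension count, the free points of such a map have general images, and the components of $C'$ are general in their generalized Severi varieties. So if $S=Q$, they project birationally to the plane.

\begin{lm}
\label{break}
Let $y$ be a node on a residual component $A$. Suppose that $y$ breaks in the family of $A$, or that $A$ is split and $y$ breaks in the family of its lift to $Q$. Then $A$ can be replaced by the corresponding curve $C'$, and $y$ by two nodes.
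\end{lm}

\bpf
Degenerate $A$, and apply Lemma \ref{three}(a).
\epf

\subsection{Split residual curves}
\label{splitsection}

In this subsection $S=\proj^2$, the component $W$ is unsplit, and we assume Theorem \ref{main}(a). Let $K$ be a type II divisor all of whose residual components are split.

Over $Z$, the double cover of F4 is the curve $\tilde Z$ branched at the marked points of odd weight. Over a residual component $A$, it is the disjoint union of a lift $\tilde A$ and its conjugate. Once the lifts are chosen, each node $y_j$ determines a point $z_j\in\tilde Z$, at which the lift is attached.

Suppose that $\tilde Z$ is connected. Then {\em every choice of the $z_j$ occurs in $K$}. Indeed, the variety of all choices of the curves $\tilde A$ (with their given data) and the points $z_j$ maps to $\tilde Z^k$. Each of its components dominates, and the fibers are irreducible by Theorem \ref{main}(a). So it is irreducible, and it has the same dimension as $K$.

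\begin{lm}
\label{tangent}
If all residual components are tangent lines, then any two can be merged as in Lemma \ref{merge}.
\end{lm}

\bpf
Here $g=0$, so some weight is odd, and $\tilde Z$ is connected. Lift the two lines to rulings of different families, and let $z_1$ tend to $z_2$. Apply Lemma \ref{three}(b) at the limit. By F4, the new component lifts to an irreducible curve of bidegree $(1,1)$ tangent to the diagonal. This is the graph of a parabolic transformation, which is not $\iota$-invariant. So the new component is birational onto its image.
\epf

\begin{lm}
\label{elliptic}
Suppose that $R$ is connected and has at least two nodes. Then for some two nodes, the weights $\ga_1,\ga_2$ can be replaced by $e,\ \ga_1+\ga_2-e$, where $0<e<\min(\ga_1,\ga_2)$. The new residual curve is connected.
\end{lm}

\bpf
{\em Step 1: a degenerate map.} By Lemma \ref{move}(c) on $Q$, any two nodes $y_1,y_2$ can be made to collide on $R$, over a general point of $E$. We arrange that $z_1$ and $z_2$ tend to different points of $\tilde Z$. If $\tilde Z$ is connected, this is possible because every choice occurs. If not, some two $z_j$ lie on different components of $\tilde Z$, because $W$ is unsplit, and we choose those nodes.

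The limit $f_0\in K$ has source $Z\cup B_0\cup R$. Here $B_0=T_1\cup T_2$ is a contracted cycle of two rational curves, $T_1$ meets $Z$ at a point $q_1$, and $T_2$ meets $R$ at a point $q_2$. The contact of $R$ at $q_2$ is $w=\ga_1+\ga_2$. By our choice, the double cover of $B_0$ is connected. The winding numbers at the two nodes of $B_0$ are $\ga_1$ and $\ga_2$, as one sees along $K$.

{\em Step 2: maps in which $q_2$ persists.} Consider a point of $\wbar$ with source of the form $Z\cup B_0\cup R$, and a nearby map in which $q_2$ persists. There is no marked point near $B_0$. So by F2, the connected component of the preimage of $E$ containing $q_2$ is not contracted. Hence the whole curve specializing to $Z\cup B_0$ maps into $E$. It has degree 1 and arithmetic genus 1, so $q_1$ persists too. The source is thus $Z\cup B\cup R$, where $B$ is contracted, and is either $B_0$ or irreducible.

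Suppose that $B$ is irreducible. Along an arc of maps in $W$ tending to this one, divide $\eta$ by a suitable power of the parameter. The limit is a rational function $\phi$ on $B$ with divisor $w(q_1-q_2)$. In particular, there are only finitely many possibilities for a singular $(B,q_1,q_2)$. The rest of the map is of type II and genus $g-1$, and depends on at most $\Up-2$ parameters. So in a divisor along which $q_2$ persists, $B$ is smooth, and it varies while the rest of the map stays fixed.

{\em Step 3: the order of $q_1-q_2$.} By F1, there is such a divisor $D$ through $f_0$. Let $M$ be the order of $q_1-q_2$, and put $e=w/M$. Then $\phi=\phi_0^e$, where $\phi_0$ has divisor $M(q_1-q_2)$. Near $f_0$, the double cover of $B$ is connected and is given by $\sqrt\phi$, so $e$ is odd. Also $\ga_1$ and $\ga_2$ are winding numbers of $\phi$, so they are multiples of $e$. They are even, so $e<\min(\ga_1,\ga_2)$.

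{\em Step 4: another cusp.} The modular curve $X_1(M)$ is irreducible. So within $D$ we may take $(B,q_1,q_2)=(\com^*/\tau^{M\mathbb Z},1,\tau)$, and let $\tau\to0$. The limit $f_0'\in D$ again has source $Z\cup B_0\cup R$. The winding numbers of $\phi_0$ on the two necks are $1$ and $M-1$. So those of $\eta$ near $f_0'$ are $e$ and $w-e$, by F3.

Take a divisor through $f_0'$ along which a node of $B_0$ persists. By Step 2, the node $q_2$ is smoothed. So $T_2\cup R$ deforms into a component that does not map into $E$. Its contact at the persisting node is the winding number, which is positive. By F2, the components specializing to $T_1$ and $Z$ map into $E$. Hence the other node of $B_0$ persists. Finally $q_1$ is smoothed, since otherwise there would be only $\Up-2$ parameters. This is the required divisor.
\epf

\subsection{The standard divisor}

Let all points be assigned, let $W$ be unsplit, and let $\ka\ge3$. We define {\em standard} type II divisors by conditions depending only on the datum.

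\begin{enumerate}
\item[{\bf S1.}] Suppose that $S=\proj^2$ and $d-1$ marked points lie over one point $p$, or that $S=Q$ and $\min(a,b)=1$. Then $g=0$. The residual curve of a full divisor consists of lines through $p$, or of rulings of one family, each with one node of weight 1. Call full divisors standard.

\item[{\bf S2.}] Suppose that $S=\proj^2$, that $g=0$, and that all weights not absorbed by a full divisor are even. Fix a point $p$ whose largest weight $w'$ is odd and satisfies $N+w-w'>0$, where $w$ is the next weight over $p$ (or 0). Call a divisor standard if $R$ is connected, and the absorbed points are those of a full divisor except that $w$ replaces $w'$ over $p$. The single node then has odd weight $N+w-w'$. If there is no such $p$, call full divisors standard.

\item[{\bf S3.}] In all other cases, call a full divisor standard if $R$ is connected and unsplit, and the nodes have weights $1,\dots,1,N-j$, with $j=\min(g,N-1)$ initial ones.
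\end{enumerate}

In S2, the point $p$ exists except for one kind of datum. Indeed, there are at least two odd weights, all absorbed by a full divisor, and $n\ge6$ is even. If the smallest odd weight $w'$ does not qualify, then $w'\le n-w'\le3$. So there are exactly two points $p_i$, each with largest weight 3. If neither qualifies, neither carries another marked point. Then $d=3$, the weights are $(3,3)$, and $R$ is a tangent line.

\begin{pr}
\label{standard}
Let $W$ be unsplit. If $S=\proj^2$, assume Theorem \ref{main}(a).
\begin{enumerate}
\item[(a)] If $\ka\ge3$ and all points are assigned, then $\wbar$ has a standard divisor.
\item[(b)] A free point $x$ of weight $w\ge2$ breaks. If $g\geq1$, it breaks connectedly.
\end{enumerate}
\end{pr}

\bpf
We prove both parts by induction on $\ka$, first for $Q$ and then for $\proj^2$. On $Q$, the clauses about split curves are vacuous.

(a) Start with a full divisor. In case S1 we are done. Otherwise we can make $R$ connected by Lemmas \ref{merge} and \ref{tangent}. Indeed, if no two components can be merged by Lemma \ref{merge}, then all are lines of the same kind. Outside case S1, they must be tangent lines.

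If $g=0$, there is now a single node. In case S3 the divisor is standard. In case S2, apply Lemma \ref{exchange} at $p$, if $p$ exists.

Let $g\ge1$. Among full divisors with $R$ connected, choose one with the number $k$ of nodes maximal, and then with $\sum\ga_j^2$ maximal.

We claim that $R$ is unsplit. Suppose not. If $k\geq2$, Lemma \ref{elliptic} increases $\sum\ga_j^2$. So $k=1$, the curve $R$ has genus $g$, and its node has even weight $N$. If $N\ge4$, part (b) on $Q$ and Lemma \ref{break} increase $k$. So $N=2$ and $n=6$. Since $k=1$ and $W$ is unsplit, $\tilde Z$ is connected, so at least two absorbed weights are odd. The weights remaining on $R$ are even. So the largest ones over the various $p_i$ add up to at most 4. The lift of $R$ to $Q$ therefore has $n\le 4/2+1=3$, and it is rational by Lemma \ref{pencil}. This contradiction proves the claim.

If $R$ has positive genus, then all nodes have weight 1, since otherwise (b) and Lemma \ref{break} increase $k$. So $k=N\le g+1$, and the divisor is standard.

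If $R$ is rational, then $k=g+1\le N$. Suppose that two nodes have weights $\ga_1\ge\ga_2\ge2$. Break $y_2$. This divides $R$ into two components, and the one containing $y_1$ has at least two nodes. Merge $y_1$ with the new node on the other component, whose weight is $c$, say. The residual curve is connected again, and the two weights have become $\ga_1+c$ and $\ga_2-c$. This increases $\sum\ga_j^2$. So at most one weight exceeds 1, and the divisor is standard.

(b) Unsplit lines have all weights equal to 1. Suppose that $\ka=2$. The weights are $(2)$ on $Q$, and $(2,1,1)$ or $(3,1)$ on $\proj^2$. The curves with given contact points lie in a pencil, which contains a pair of distinct lines through the image of $x$. So $x$ breaks.

Let $\ka\ge3$. It is enough to find a type II divisor that absorbs $x$ and has a node of weight less than $w$. For then we can move $x$ along $Z$ to that node, and apply Lemma \ref{three}(c). The point $x$ breaks connectedly if $R$ is connected and has another node. To find the divisor, we may assign the free points to general positions.

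If $g\ge1$, then $N\ge2$ by Lemma \ref{pencil}, and a standard divisor will do.

If $g=0$ and $w\ge3$, start with a full divisor. A node of weight at least 3 breaks, by induction if its component is unsplit, and by the result on $Q$ if not. Repeated use of Lemma \ref{break} makes all weights at most 2.

If $g=0$ and $w=2$, start with a standard divisor. It absorbs $x$ and has an unsplit residual component. If the node of this component has weight at least 2, break it. One of the two pieces is again unsplit, because a rational plane curve is unsplit exactly when it has an odd weight. Continuing, we reach a node of weight 1.
\epf

\subsection{The branches along a standard divisor}

The use of Chebyshev polynomials in the next proof comes from the analysis of the tacnode in [CH], Section 4.

\begin{pr}
\label{branch}
Let all points be assigned. Let $f_0$ be a general member of a type II divisor in which at most one node has weight greater than 1. Then $f_0$ lies in the closure of only one component of $V$.
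\end{pr}

\bpf
Let $y$ be a node of the largest weight $m$. Glue $Z$ and $R$ at each node in the way that their images meet in $S$. We get a curve $X_0$ whose singularities are ordinary nodes and a tacnode of order $m$ at $y$. The map $X_0\to S$ is unramified. So it extends to a local isomorphism $S'\to S$, where $S'$ is a smooth analytic surface containing $X_0$.

Let $\cd$ be the germ of the space of compact curves in $S'$ near $X_0$ that contain, for each $i$, the subscheme of length $w_i$ at $x_i$ of the preimage of $E$. Put $\cn=\oh_{X_0}(X_0)$ and $P=\sum w_ix_i$, and let $\cn_R$ be the normal bundle of $R$. There is an exact sequence
$$
0\to\cn_R(-P)\to\cn(-P)\to\oh_Z\to0 .
$$
On a component $A$ of $R$, the bundle $\cn_R(-P-\sum\ga_jy_j)$ has degree $\ka(A)+2g(A)-2$. So
\begin{equation}
\label{vanish}
H^1\bigl(\cn_R(-P-\textstyle\sum\ga_jy_j)\bigr)=0 .
\end{equation}
It follows that $H^1(\cn(-P))=0$. Hence $\cd$ is smooth, with tangent space $H^0(\cn(-P))$, of dimension $\Up+m-1$.

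The equation of a curve $X\in\cd$, restricted to $Z$, is a constant $t$ times a section with divisor $P|_Z$. The differential $dt$ is the surjection onto $H^0(\oh_Z)$.

Suppose that $m\ge2$. Near $y$, the Weierstrass equation of $X$ is quadratic in $\eta$, and its constant term is $t$ times a unit. After rescaling $\eta$ and changing the coordinate $\xi$, holomorphically in $X$, it becomes
$$
\eta^2+b(\xi)\eta+t=0,\qquad b(\xi)=\xi^m+a_2\xi^{m-2}+\dots+a_m .
$$
On $\ker dt=H^0(\cn_R(-P))$, the differential of $(a_2,\dots,a_m)$ is the restriction to $(m-1)y$. This is surjective by (\ref{vanish}). So $(a_2,\dots,a_m,t):\cd\to\com^m$ is a submersion.

A member of $V$ close to $f_0$ lifts to $S'$, and its image is a curve $X\in\cd$ with $t\ne0$. Near $y$, its source is an annulus that doubly covers the $\xi$-disc. So $b^2-4t$ has exactly two roots of odd multiplicity, and hence at most $m+1$ distinct roots. A root of multiplicity $r$ is a root of $b'$ of multiplicity $r-1$, so there are at least $m+1$ distinct roots. Thus two roots are simple and $m-1$ are double, and
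$$
m^2(b^2-4t)=h\cdot(b')^2
$$
for a monic quadratic $h$. The solutions of this equation are the Chebyshev polynomials: for some $s$,
$$
b(z+s/z)=z^m+(s/z)^m,\qquad t=s^m .
$$
As $s$ varies, this describes an irreducible curve germ in $\com^m$. Its preimage $\cd'\subset\cd$ is an irreducible germ of dimension $\Up$. If $m=1$, put $\cd'=\cd$.

A component of $V$ with $f_0$ in its closure gives subsets of $\cd'$ of full dimension, arbitrarily near $X_0$. So its closure in $|\be|$ is the Zariski closure of the image of $\cd'$. Since $V$ injects into $|\be|$, there is only one such component.
\epf

\subsection{Conclusion of the proofs}

\noindent{\em Proof of Theorem \ref{main}. }
We show that there is at most one unsplit component, by induction on $\ka$, first for $Q$ and then for $\proj^2$. Every component dominates $E^F$, so we may assume that all points are assigned. If $\ka\le2$, then $V$ is at most a point or is open in a pencil.

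Let $\ka\ge3$. By Proposition \ref{standard}(a), every unsplit component has a standard divisor. All standard divisors have the same image in the space of stable maps. This is clear in case S1 and for the weights $(3,3)$. In the other cases, $R$ is connected and unsplit, and its datum is determined by that of $V$, so it follows by induction. At most one node of a standard divisor has weight greater than 1. So the components coincide, by Proposition \ref{branch}.

Finally, the plane curves of type $\{a,b\}$ are the images of an open subset of a generalized Severi variety on $Q$, which is irreducible if it is not empty.
\epf

\noindent{\em Proof of Corollary \ref{severi}. }
Let $D$ be the class, and $E'$ the proper transform of $E$. We may assume that $D^2\ge0$, since otherwise there is at most one integral curve. The divisor $K_X+E'$ is the pullback of $K_S+E$. So every component of the Severi variety has dimension at least
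$$
-K_X\cdot D+g-1=\ka+g-1+D\cdot E' .
$$
Its general member is not $E'$. It gives a point of some $V$, in which the contact points over the centers of the blow-ups are assigned, and the other $F\le D\cdot E'$ contact points are free. By Proposition \ref{dimension}, we have $F=D\cdot E'$, and we obtain a general point of a component of $V$.

So the free points have weight 1, the map to $S$ is an immersion, and the curve does not meet $E'$ over the centers. The number of branches of weight at least $r$ over a center $p$ is then the multiplicity of $D$ at the $r$th point blown up over $p$, or 0 if there is no such point. Thus the datum is determined by $D$ and $g$, and distinct components of the Severi variety give distinct components of one $V$. If the centers are distinct points of $E$, all weights are 1. Now apply Theorem \ref{main}.
\epf

\noindent{\em Proof of Corollary \ref{count}. }
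An unsplit rational curve has an odd weight, and a curve of bidegree $(a,b)$ has genus at most $(a-1)(b-1)$. So by Theorem \ref{main}, we need only show that the listed loci are not empty. We may assume that all points are assigned.

Let $1\le a\le b$. Choose a general map $(X_0:X_1)$ of degree $a$ from $\proj^1$ to $\proj^1$, and a preimage $t_i$ of each $p_i$, with linear form $\ell_i$. Since $X_0$ and $X_1$ are coprime, the equation
$$
X_0Y_1-X_1Y_0=\prod\ell_i^{w_i/2}
$$
has a solution in forms $Y_0,Y_1$ of degree $b$. Their common zeros are among the $t_i$, and adding a general multiple of $(X_0,X_1)$ removes them. The resulting map to $Q$ has the required contact with the diagonal. It is birational onto its image, since $t_i$ is unramified and is the only preimage of $(p_i,p_i)$. So each type occurs in genus 0, by Proposition \ref{dimension}.

Now suppose that the general member of a component, on either surface, has singular image. It is an immersion, so two points of its source have the same image, and this image is not on $E$. Glue them. We get a stable map of genus $g+1$, whose deformations with the given contact depend on at least $\ka+g$ parameters. Those with singular source depend on only $\ka+g-1$, so the map can be smoothed. On $Q$ this produces every genus up to $(a-1)(b-1)$.

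For the unsplit component, start in the plane with a rational curve of type $\{1,d-1\}$. Its lift is an embedding, so the two glued points have different lifts. The double cover of the glued curve is therefore connected. It stays connected under smoothing and further gluing. This produces every genus from 1 to $\binom{d-1}{2}$.
\epf

\end{document}
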